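\documentclass[a4paper]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\FG}{\mathbf{G}}\newcommand{\FH}{\mathbf{H}}
\newcommand{\FP}{\mathbf{P}}\newcommand{\FT}{\mathbf{T}}
\newcommand{\BA}{\mathbb{A}}\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CE}{\mathcal{E}}\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}\newcommand{\CS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\D}{\mathrm{D}}\newcommand{\Mat}{\mathrm{M}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}\newcommand{\Sym}{\mathrm{Sym}}
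\newcommand{\Ad}{\mathrm{Ad}}\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\diag}{\mathrm{diag}}\newcommand{\Speh}{\mathrm{Speh}}
\newcommand{\Ht}{\mathrm{ht}}\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title{On the equidistribution of Guo-Jacquet cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a version of Duke's theorem in every rank. The closed orbits
attached to the quadratic subfields of a suitable division algebra of
degree $2n$ over $\BQ$ equidistribute with an explicit power saving in
the discriminant, whose exponent grows like $n^2$. For odd $n$ we show
that the optimal exponent in mean square is $(n^2+1)/8$.
\end{abstract}

\section{Introduction}

\paragraph{History}
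Waldspurger's theorem \cite{wa} says when a toric period on a
quaternion algebra vanishes, and it also says how large the period is.
Combined with a subconvex bound, the second statement gives the
equidistribution of CM points and closed geodesics with an explicit
rate. This is Duke's theorem (\cite{du}, \cite{cu}).

J. Guo and H. Jacquet \cite{guo} proposed a generalization to inner
forms of $\GL_{2n}$, where the torus is replaced by the centralizer of
a quadratic field $E$. For the relevant relative trace formulae, Guo
proved the fundamental lemma and C. Zhang \cite{zh} proved the
$p$-adic smooth transfer. See \cite{fmw}, \cite{xz} and \cite{cl} for
later work in this direction. By a different method, N. Matringe, O.
Offen and C. Yang \cite{moy} found a criterion for the nonvanishing of
the period on any representation whose Jacquet-Langlands transfer is
cuspidal.

Our subject is the quantitative side of the problem: how fast do the
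Guo-Jacquet cycles equidistribute when $E$ varies? For $n\geq2$ they
are invariant under unipotent flows, so Ratner's theory applies
\cite{mos}. Its effective versions (\cite{emv}, \cite{emmv},
\cite{wi}, \cite{elmw}) save a small unspecified power of the volume.
As far as we know, no explicit exponent was available for any
$n\geq2$. To find the true exponent one has to treat the whole
spectrum, because the largest periods can come from representations
whose transfer is not cuspidal.

\paragraph{Results of this article}
Let $\D$ be a central division algebra of degree $N=2n$ over $\BQ$,
and $R$ its set of ramified primes. We assume that $\D_\infty$ is
split and that $\D_p$ is a division algebra for each $p\in R$. Put
$\FG=\D^\times/\BQ^\times$, and let $\mu$ be the invariant probability
measure on the compact space $[\FG]=\FG(\BQ)\backslash\FG(\BA)$. Fix a
maximal order $\CO$, a finite set of places $S\supset R\cup\{\infty\}$,
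and a compact open subgroup $K=\prod_pK_p$ such that $K_p$ is the
image of $\CO_p^\times$ for $p\notin S$.

For $v\in S$, fix $x_v\in\D_v$ of reduced trace zero with
$x_v^2=d_v\in\BQ_v^\times$. Call a quadratic field $E$
\emph{admissible} if $E_v\simeq\BQ_v[x_v]$ for all $v\in S$. For each
such $E$, choose an embedding $E\subset\D$ and $g\in\FG(\BA)$ with
$$g_v^{-1}E_vg_v=\BQ_v[x_v]\quad(v\in S),\qquad
g_p^{-1}\CO_Eg_p\subset\CO_p\quad(p\notin S).$$
Let $\FH\subset\FG$ be the image of the centralizer of $E$, and put
$$\mu_E(\phi)=\int_{[\FH]}\phi(hg)\dd h,$$
where $\mathrm{d}h$ has total mass one. Write $\Delta_E$ for the
absolute discriminant of $E$ and $\eta_E$ for its quadratic character.
Let $m$ be the odd part of $n$, and set
$$\kappa=\frac{n^2}{4}-\frac{n(m^2-1)}{8m},\qquad
\vartheta=\begin{cases}3/16&\text{if $n$ is odd},\\
n/(4m)&\text{if $n$ is even}.\end{cases}$$
Thus $\kappa=(n^2+1)/8$ when $n$ is odd. We denote by $\CS_l$ the
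$L^2$-Sobolev norm of order $l$ on $[\FG]/K$.

\begin{thm}\label{thm. main}
For each $\epsilon>0$ there exists $l$ such that
$$|\mu_E(\phi)-\mu(\phi)|\ll
\Delta_E^{-\kappa+\vartheta+\epsilon}\,\CS_l(\phi)$$
for all admissible $E$ and all $\phi\in C^\infty([\FG]/K)$. If
$n\geq2$ and $K_p$ contains the image of $\CO_p^\times$ for some
$p\in R$, then
$$|\mu_E(\phi)-\mu(\phi)|\ll
\Delta_E^{-n(n-1)/4+\epsilon}\,\CS_l(\phi).$$
\end{thm}

The cycle has volume $V=\Delta_E^{n^2/2+o(1)}$, so the second bound is
$V^{-1/2+1/(2n)+\epsilon}$, which is close to square-root
cancellation. At a general level such a bound is false. For odd $n$ we
can remove $\vartheta$ on average, and what remains is optimal.

\begin{thm}\label{thm. sharp}
Suppose that $n$ is odd.
\begin{enumerate}
\item For each $\epsilon>0$ there exists $l$ such that
$$\sum_{X\leq\Delta_E\leq2X}|\mu_E(\phi)-\mu(\phi)|^2\ll
X^{1-2\kappa+\epsilon}\,\CS_l(\phi)^2,$$
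where $E$ runs over admissible fields.
\item Assume that $2\notin R$, $S=R\cup\{\infty\}$ and $d_\infty<0$.
If $K$ is small enough, there exist $\phi\in C^\infty([\FG]/K)$ with
$\mu(\phi)=0$ and a cuspidal representation $\sigma$ of $\PGL_2(\BA)$
such that
$$|\mu_E(\phi)|^2\asymp\Delta_E^{-2\kappa}\,
\frac{|L(\frac12,\sigma\otimes\eta_E)|}{L(1,\eta_E)^2}$$
for all admissible $E$. For this $\phi$, the bound in (1) fails if
$\kappa$ is replaced by any larger number.
\end{enumerate}
\end{thm}

So for odd $n$ the first exponent in Theorem \ref{thm. main} is within
$3/16$ of the best possible one. To close this gap one would have to
prove the Lindel\"of bound for $L(\frac12,\sigma\otimes\eta_E)$.

Here is a consequence in classical terms. Equip
$\mathcal{X}_\pm=\{y\in\Mat_N(\BR): y^2=\pm1,\ \mathrm{tr}\,y=0\}$
with a measure invariant under conjugation.

\begin{cor}\label{cor. counting}
Let $n\geq2$. For each fundamental discriminant $d\neq1$ such that no
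prime of $R$ splits in $\BQ(\sqrt d)$, there is a number $V_d>0$ with
the following property. For $w\in C_c^\infty(\mathcal{X}_\pm)$ and
$\pm d>0$,
$$\frac1{V_d}\sum_{\substack{x\in\D,\ x^2=d\\ (d+x)/2\in\CO}}
w\bigl(x/\sqrt{|d|}\bigr)=\int_{\mathcal{X}_\pm}w
+O_{w,\epsilon}\bigl(|d|^{-n(n-1)/4+\epsilon}\bigr).$$
\end{cor}

We do not treat noncompact quotients, and we prove no lower bound for
even $n$. As in Duke's theorem, the constants depend on Siegel's lower
bound for $L(1,\eta_E)$.

We now describe the proof. Following \cite{moy}, which builds on
\cite{jlr}, we write $\mu_E(\phi)^2$ as the residue of an open
intertwining period on $\GL_2(\D)$. Three further steps are needed.
First, we compute the local factors at all $p\notin S$, including
those dividing $\Delta_E$, for arbitrary unramified representations.
Second, we extend the residue formula to the whole spectrum. Its
normalizing constant can then be read off from the trivial
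representation. Third, we obtain bounds that are polynomial in the
representation. For this we make no study of the local periods at $S$.
Instead we compare $E$ with one fixed field $E_0$ and apply Jensen's
inequality on a small circle, which works even if the central value
attached to $E_0$ vanishes.

\paragraph{Structure of this article}
Notations are fixed in \S\ref{sec. notations}. The doubled symmetric
pair is described in \S\ref{sec. pair}, and its local integrals are
computed in \S\ref{sec. local}. In \S\ref{sec. intertwining} we study
the intertwining operator near the origin. The residue formula and the
bound for a single period are proved in \S\ref{sec. residue}, and the
theorems are deduced in \S\ref{sec. proof}.

\section{Notations and conventions}\label{sec. notations}

\paragraph{Algebras}
The reduced norm of $\D$ is denoted by $\nu$. For $p\notin R$ we
identify $\CO_p$ with $\Mat_N(\BZ_p)$. The local invariants of $\D$
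have exact denominator $N$, hence odd numerators, and their sum is an
integer. Therefore $|R|$ is even.

\paragraph{Representations}
We use the following facts from \cite{ba} and \cite{mw1}. The space
$L^2([\FG])$ satisfies multiplicity one and strong multiplicity one.
Each irreducible $\pi\subset L^2([\FG])$ has a transfer
$\Pi=\Speh(\sigma,k)$ to $\GL_N(\BA)$. Here $\sigma$ is a unitary
cuspidal representation of $\GL_r(\BA)$, $rk=N$, and
$\Pi_v\simeq\pi_v$ for $v\notin R$. For $p\in R$, either $k=1$ and
$\sigma_p$ is square-integrable, or $\sigma_p$ is supercuspidal. In
both cases $\pi_p$ has Langlands parameter $\sigma_p\otimes[k]$, where
$[k]$ is the irreducible representation of $\mathrm{SL}_2$ of
dimension $k$. Conversely, every $\Speh(\sigma,k)$ with trivial
central character that satisfies these conditions at $R$ is a
transfer. The representation $\pi$ is a character if and only if
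$r=1$. The letters $\Pi,\sigma,k,r$ always have this meaning.

For $p\in R$, let $H_p$ be the centralizer of $x_p$ in $\D_p^\times$
and $\eta_p$ the quadratic character of $\BQ_p[x_p]$. If $\pi_p$ has a
nonzero $H_p$-fixed vector, then its parameter $\varphi$ is symplectic
and
\begin{equation}\label{equ. dichotomy}
\varepsilon(\tfrac12,\varphi)\,
\varepsilon(\tfrac12,\varphi\otimes\eta_p)\,\eta_p(-1)^n=-1.
\end{equation}
This is a theorem of H. Xue \cite{xue}. The converse holds for
$p\neq2$, by a theorem of V. S\'echerre \cite{se}.

\begin{lem}\label{lem. odd}
Suppose that $r\geq2$ and that $\mu_E$ is nonzero on $\pi$. Then $\pi$
and $\sigma$ are self-dual, and $k$ is odd.
\end{lem}

\begin{proof}
For $p\notin R$, $\pi_p$ is self-dual by \cite{jr} and \cite{guo2}.
Strong multiplicity one gives the first assertion. Suppose that $k$ is
even and take $p\in R$. Then $\sigma_p$ is supercuspidal and
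self-dual. Since $r\geq2$, the left side of (\ref{equ. dichotomy}) is
$$\bigl(\varepsilon(\tfrac12,\sigma_p)
\varepsilon(\tfrac12,\sigma_p\otimes\eta_p)\bigr)^k\eta_p(-1)^n
=\eta_p(-1)^{rk/2}\eta_p(-1)^n=1,$$
a contradiction.
\end{proof}

\paragraph{L-functions}
We write $L$, $L^S$ and $\Lambda$ for finite, partial and complete
L-functions. Put
\begin{gather*}
L_E(s)=L^S(\tfrac12+s,\Pi\otimes\eta_E)
=\prod_{i=1}^kL^S(s+1+\tfrac k2-i,\sigma\otimes\eta_E),\\
Z_v(s)=L(\tfrac12+s,\Pi_v)\,L(\tfrac12+s,\Pi_v\otimes\eta_{E,v})\,
\frac{L(2s,\Pi_v,\wedge^2)}{L(1+2s,\Pi_v,\Sym^2)}.
\end{gather*}

\paragraph{Estimates}
We only consider $\pi$ with $\pi^K\neq0$. The conductor of $\sigma$ is
then bounded. The letter $A$ denotes a positive exponent which may
change from line to line. It and all implied constants may depend on
$\D,S,K,(x_v)$ and on the small parameters $\epsilon,\delta$, but not
on $\pi$ or $E$. We write $\langle F\rangle_\delta$ for the mean value
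of a function $F$ on the circle $|s|=\delta$.

\section{The doubled symmetric pair}\label{sec. pair}

Up to the end of \S\ref{sec. residue}, $\pi$ is self-dual. Let $\fb$
be the invariant form
$\phi_1\otimes\phi_2\mapsto\mu(\phi_1\phi_2)$ on $\pi\otimes\pi$.

\subsection{Eisenstein series}
Let $\FG'=\GL_2(\D)/\BQ^\times$ and let $\FP$ be the upper triangular
subgroup. By taking the bottom row, we identify $\FP\backslash\FG'$
with the variety of left $\D$-lines in $\D^2$. Let $K'$ be the image
of $\mathrm{O}(2N)\times\prod_p\GL_2(\CO_p)$. A \emph{section} is a
smooth function $f:K'\to\pi\otimes\pi$ which is equivariant under
$\FP(\BA)\cap K'$. For
$y=\left(\begin{smallmatrix}a&*\\0&a'\end{smallmatrix}\right)u$ with
$u\in K'$, put
$$\Ht(y)=\log|\nu(a)/\nu(a')|,\qquad
f_s(y)=e^{(s+n)\Ht(y)}\,(\pi(a)\otimes\pi(a'))f(u).$$
All sections will be invariant under a fixed open subgroup of the
finite part of $K'$, which is maximal outside $S$ and small enough in
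terms of $K$.

For $K'$-finite $f$, let $\CE(s,f)$ be the Eisenstein series attached
to $f_s$. Its constant term is $f_s+(M(s)f)_{-s}$. Both $\CE(s,f)$ and
$M(s)f$ are meromorphic, and holomorphic on $\re s=0$, and the first
has no worse poles than the second \cite[IV.1]{mw2}. If $f$ has
$K'_\infty$-type $\tau$, its \emph{size} is
$C=2+\|\lambda_\pi\|+\|\tau\|$. Here $\lambda_\pi$ is the
infinitesimal character of $\pi_\infty$, and $\|\tau\|$ is the norm of
a highest weight.

\subsection{Orbits}\label{subsec. orbits}
Write $\CO_E=\BZ[x]$, and let $Q(X)=X^2-tX+t'$ be the minimal
polynomial of $x$. Let $\FH'\subset\FG'$ be the image of the
centralizer of the matrix $\Theta$ below, and define $\xi(y)$ for
$y\in\D$ by
$$\Theta=\begin{pmatrix}0&-t'\\1&t\end{pmatrix},\qquad
\xi(y)=\begin{pmatrix}0&-1\\1&y\end{pmatrix}.$$
We embed $\FG$ in $\FH'$ by $a\mapsto\diag(a,a)$. Since
$(1,y)\Theta=y(1,y)-(0,Q(y))$, the $\Theta$-stable lines in $\D^2$ are
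the $\D(1,y)$ with $Q(y)=0$. So $\FH'(\BQ)$ has two orbits on lines.

The lines that are not stable form the open orbit. It contains
$\D(0,1)$, whose stabilizer is $\FG$. The stable lines form a single
closed orbit, by the Skolem-Noether theorem. Let $\FP_x$ be the
stabilizer of $\D(1,x)$. The matrix $\xi(x)\Theta\xi(x)^{-1}$ is
conjugate to $\diag(t-x,x)$ by a unipotent element of $\FP$. Hence
$\xi(x)\FP_x\xi(x)^{-1}$ has as diagonal entries all pairs $(a,a')$
centralizing $E$, and its modulus character is
$|\nu(a)/\nu(a')|^n$.

The function $\Ht$ is bounded above on $\FH'(\BA)$. Indeed, if
$h=\left(\begin{smallmatrix}a&*\\0&a'\end{smallmatrix}\right)u$
commutes with $\Theta$, then $a'^{-1}a$ is the lower left entry of
$u\Theta u^{-1}$, which stays in a compact set.

For $v\in S$, let $H'_v\subset\FG'(\BQ_v)$ be the image of the
centralizer of
$\Theta_v=\left(\begin{smallmatrix}0&d_v\\1&0\end{smallmatrix}\right)$,
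and $P'_v\subset H'_v$ the stabilizer of $\D_v(1,x_v)$. These groups
do not depend on $E$. Write $g_v^{-1}xg_v=c_vx_v+b_v$ with
$b_v,c_v\in\BQ_v$, and put
$\gamma_v=\left(\begin{smallmatrix}1&b_v\\0&c_v\end{smallmatrix}\right)^{-1}$
and $\gamma=(\gamma_v)_{v\in S}$. Then
\begin{equation}\label{equ. gamma}
\gamma_v^{-1}\Theta\gamma_v=c_v\Theta_v+b_v,\qquad
\xi(c_vx_v+b_v)\gamma_v=\diag(c_v^{-1},1)\,\xi(x_v).
\end{equation}
The two orbits give the integrals
\begin{align*}
J_S(s,f)&=\int_{\FG(\BQ_S)\backslash H'_S}\fb(f_s(h))\dd h,\\
I_E(f)&=\int_{P'_S\backslash H'_S}
(\mu_E\otimes\mu_E)\bigl(f_0(\xi(x_S)h)\bigr)\dd h,
\end{align*}
where the measures are fixed independently of $E$. The second
integrand transforms by the modulus character of $P'_S$, and the
quotient is compact. The first integral converges for $\re s>n$. To
see this, parametrize a subset of full measure of
$\FG(\BQ_v)\backslash H'_v$ by
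\begin{equation}\label{equ. coordinates}
y+\Theta_v=\begin{pmatrix}y^2-d_v&y\\0&1\end{pmatrix}\xi(y),
\qquad \mathrm{d}h=|\nu(y^2-d_v)|^{-N}\dd y,\qquad y\in\D_v.
\end{equation}
The integrand with respect to $\mathrm{d}y$ is then
$O(e^{N\Ht(\xi(y))})$, which is integrable.

\subsection{Test sections}

\begin{lem}\label{lem. test section}
For each smooth $\phi\in\pi^K$ there is a section $f^\phi$ with
$I_E(f^\phi)=\mu_E(\phi)^2$ for every admissible $E$. Each Sobolev
norm of $f^\phi$ is $O(\CS_l(\phi)^2)$ for some $l$.
\end{lem}

\begin{proof}
Choose a smooth local section $\varsigma$ of
$\FG'(\BQ_S)\to\FP(\BQ_S)\backslash\FG'(\BQ_S)$ near the line
$\D_S(1,x_S)$, which maps the closed orbit into $\xi(x_S)H'_S$. Choose
a bump function $\beta\geq0$ at this line, with small support. Define
$f_0^\phi(\varsigma(y))=\beta(y)\,\phi\otimes\phi$, and extend by
equivariance and by zero. Then $I_E(f^\phi)=c\,\mu_E(\phi)^2$, where
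$c>0$ depends only on $\varsigma$ and $\beta$. We scale $\beta$ so
that $c=1$. Since $\varsigma$ and $\beta$ are independent of $\pi$,
the level and the Sobolev norms of $f^\phi$ are as required.
\end{proof}

\section{Local calculations}\label{sec. local}

\subsection{A counting identity}
Fix $p\notin S$ and put $\fo=\CO_E\otimes\BZ_p$. Let $\eta(p)$ be $1$,
$-1$ or $0$ according as $p$ is split, inert or ramified in $E$. For a
finite $\BZ_p$-module $W$, let $c(W)$ be the number of $\fo$-module
structures on $W$. For $a\geq0$ and $w\in W$, put
$W[a,w]=(W\oplus\BZ_pe)/(p^ae-w)$. We define two operators on
functions of isomorphism classes of finite $\BZ_p$-modules:
$$(U_yF)(W)=\sum_{a\geq0}\frac{y^a}{|W|}\sum_{w\in W}F(W[a,w]),\qquad
(V_yF)(W)=\sum_{\chi}y^{\ell(\chi)}F(\ker\chi).$$
Here $y$ is a formal variable, $\chi$ runs over
$W^\vee=\Hom(W,\BQ_p/\BZ_p)$, and $p^{\ell(\chi)}$ is the order of
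$\chi$.

\begin{lem}\label{lem. operators}
We have
$$U_yV_{y'}=\frac{1-yy'}{1-pyy'}\,V_{y'}U_y,\qquad
U_yc=\frac{1-y^2}{(1-y)(1-\eta(p)y)}\,V_yc.$$
\end{lem}

\begin{proof}
(1) Fix $\chi_0\in W^\vee$, with kernel $W_0$ and order $p^j$. An
extension $\chi$ of $\chi_0$ to $W[a,w]$ is given by $z=\chi(e)$,
subject to $p^az=\chi_0(w)$. Let $p^b$ be the order of $z$ modulo
$\chi_0(W)$, so that $b\leq a$ and $\ell(\chi)=j+b$. For given $b$
there are $p^j\,|(\BZ/p^b)^\times|$ choices of $z$, and for given $z$
the element $w$ runs over a coset of $W_0$. Choose $w_1\in W$ with
$\chi_0(w_1)=p^bz$. Then $\ker\chi$ is generated by $W_0$ and
$p^be-w_1$, so
$$\ker\chi\simeq W_0[a-b,\,w-p^{a-b}w_1],$$
and $w-p^{a-b}w_1$ runs over $W_0$. Since $|W|=p^j|W_0|$, the
contribution of $\chi_0$ to $(U_yV_{y'}F)(W)$ is
$$y'^j\,(U_yF)(W_0)\sum_{b\geq0}|(\BZ/p^b)^\times|\,(yy')^b.$$
This proves the first identity.

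(2) The terms of $(U_yc)(W)$ correspond to $\fo$-modules $W'$
containing $W$ as a $\BZ_p$-submodule, with an element $e$ generating
$W'/W$. Replace $e$ by the character $\psi$ of $W'$ with kernel $W$
and $\psi(e)=p^{-a}$. Each $\psi$ comes from $|W|$ elements $e$. Thus
$$(U_yc)(W)=\sum_{(W',\psi)}\frac{y^{\ell(\psi)}}{|\Aut(W',\psi)|},$$
where isomorphisms are $\fo$-linear, preserve $\psi$, and are the
identity on $W$.

We attach three invariants to $(W',\psi)$. The first is the character
$\chi(w)=\psi(xw)$ of $W$. Its kernel $W_0$ is an $\fo$-submodule of
$W'$, and the second invariant is this $\fo$-structure on $W_0$. The
third is the annihilator $\fa\subset\fo$ of $\psi\in W'^\vee$. Since
$W_0$ is the common kernel of the characters in $\fo\psi$, the
quotient $W'/W_0$ is canonically $Y=(\fo/\fa)^\vee$. The submodule
$W/W_0$ corresponds to $Y_0=(\fo/(\fa+\BZ_p))^\vee$. Evaluation at $x$
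is injective on $Y_0$ and corresponds to $\chi$, so the isomorphism
$W/W_0\simeq Y_0$ is determined by $\chi$. Write $\fa=p^b\fa_0$ with
$\fo/\fa_0$ cyclic of order $p^i$. Then $b=\ell(\chi)$ and
$\ell(\psi)=b+i$.

Conversely, fix $\chi$, an $\fo$-structure on $W_0$, and $\fa_0$. To
give $(W',\psi)$ is then to give an $\fo$-extension of $Y$ by $W_0$,
together with an isomorphism between its pullback to
$\fo\otimes_{\BZ_p}Y_0$ and the extension determined by $W$. The map
$\fo\otimes_{\BZ_p}Y_0\to Y$ is injective: if $u,u'\in Y_0$ and
$u+xu'=0$, then evaluation at $1$ gives $u'(x)=0$, so $u'=u=0$. Let
$Y_1$ be its cokernel. As $\Ext^2_\fo$ vanishes, the required objects
exist. By Baer sum, their groupoid is equivalent to that of the
extensions of $Y_1$ by $W_0$. Counted with the weight $1/|\Aut|$,
their number is therefore
$$|\Ext^1_\fo(Y_1,W_0)|\,/\,|\Hom_\fo(Y_1,W_0)|=1.$$
The last equality holds because $Y_1$ has a free resolution by two
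modules of the same rank. Hence
$U_yc=\bigl(\sum_{\fa_0}y^i\bigr)V_yc$, and $\sum_{\fa_0}y^i$ is
$1-y^2$ times the zeta function of $\fo$.
\end{proof}

\subsection{The places outside $S$}
For $p$ unramified in $E$, the next formula is known from \cite{of}
and \cite{sx}; see \cite{moy}. It is close to the Littlewood
identities for Hall-Littlewood polynomials in \cite{war}. We need it
above all for $p\mid\Delta_E$.

\begin{prop}\label{prop. unramified}
Let $p\notin S$ and $\re s>n$. Give volume one to $\FG(\BZ_p)$ and
$\FH'(\BZ_p)$. For a spherical local section $f$ we have
$$\int_{\FG(\BQ_p)\backslash\FH'(\BQ_p)}\fb(f_s(h))\dd h
=Z_p(s)\,\fb(f(1)).$$
\end{prop}

\begin{proof}
Let $L_1=\BZ_p^N$. Via $h\mapsto h(L_1\oplus L_1)$, the integral is a
sum over the $\Theta$-stable lattices in $\BQ_p^N\oplus\BQ_p^N$ that
meet the first summand in $L_1$. Such a lattice contains
$L_1\oplus L_1$. Let $L_2=a'L_1\supset L_1$ be its projection to the
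second summand. The corresponding term is
$$[L_2:L_1]^{-s-n}\,\fb\bigl((1\otimes\pi_p(a'))f(1)\bigr).$$
The lattice is the graph of a map $\alpha:L_2/L_1\to\BQ_p^N/L_1$. It
is $\Theta$-stable exactly when $\alpha$ is an endomorphism of
$L_2/L_1$ with $Q(-\alpha)=0$. So each $L_2$ occurs $c(L_2/L_1)$
times.

We have to find the eigenvalue of this Hecke operator. By duality we
may sum over sublattices $L\subset L_1$ instead. Let
$\alpha_1,\dots,\alpha_N$ be the Satake parameters of $\pi_p$. There
are $\prod_ip^{a_i(N-i)}$ sublattices whose Hermite normal form has
diagonal $(p^{a_i})$. Their quotients $L_1/L$ are the modules
$0[a_1,w_1]\cdots[a_N,w_N]$, one for each choice of the $w_i$. In the
Satake transform each of them has the weight
$\prod_i(\alpha_ip^{-(N+1-2i)/2})^{a_i}$. With
$y_i=\alpha_ip^{-s-1/2}$, the eigenvalue is therefore
$(U_{y_1}\cdots U_{y_N}c)(0)$.

Now apply Lemma \ref{lem. operators}. Replace $U_{y_N}c$ by a multiple
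of $V_{y_N}c$, move $V_{y_N}$ to the left, and use $(V_yF)(0)=F(0)$.
By induction the eigenvalue is
$$\prod_i\frac{1-y_i^2}{(1-y_i)(1-\eta(p)y_i)}
\prod_{i<j}\frac{1-y_iy_j}{1-py_iy_j}=Z_p(s).$$
The case of the trivial representation gives the absolute convergence.
\end{proof}

\subsection{The places in $S$}
This subsection is used only for Theorem \ref{thm. sharp}(2). Let
$J_v(s,f)$ be the factor of $J_S(s,f)$ at $v$.

\begin{lem}\label{lem. real}
Suppose that $d_\infty=-1$ and that $\pi_\infty$ is spherical up to a
twist by $\mathrm{sgn}\circ\det$. Then there is a $K'_\infty$-finite
$f$ such that $J_\infty(s,f)/Z_\infty(s)$ is entire and nowhere zero.
\end{lem}

\begin{proof}
The determinant is positive on $H'_\infty$, and the twist does not
change $Z_\infty$. So we may take $\pi_\infty$ and $f$ spherical. Let
$\omega$ be the zonal spherical function of $\pi_\infty$ and
$(\lambda_i)$ its parameter. Modulo $\GL_N(\BR)$, we have
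$hh^t=\left(\begin{smallmatrix}1&-Y\\Y&1\end{smallmatrix}\right)$ with
$Y$ skew-symmetric of norm less than one. The Iwasawa components of
$h$ are $a=(1-Y^tY)^{1/2}$ and $a'=1$, and the invariant measure is
$(\det a)^{-N}\mathrm{d}Y$.

Substitute $X=Ya^{-1}$, so that $a=(1+X^tX)^{-1/2}$. In terms of the
$n$ double singular values $y_i$ of $Y$, the measure $\mathrm{d}Y$ is
$\prod_{i<j}(y_i^2-y_j^2)^2\prod_i\mathrm{d}y_i$. It follows that
$\mathrm{d}Y=(\det a)^{N-1/2}\mathrm{d}X$. Up to a nonzero constant,
$$J_\infty(s,f)=\int_{X=-X^t}\omega(a)\,(\det a)^{s+(N-1)/2}\dd X.$$
This is the intertwining integral for the Siegel parabolic subgroup of
$\SO(N,N)$, applied to a spherical vector. By the Gindikin-Karpelevich
formula it is a nonzero multiple of
$$\prod_{i<j}\frac{\Gamma_\BR(2s+\lambda_i+\lambda_j)}
{\Gamma_\BR(1+2s+\lambda_i+\lambda_j)}.$$
The remaining factors of $Z_\infty(s)$ are
$\Gamma_\BC(\frac12+s+\lambda_i)/\Gamma_\BR(1+2s+2\lambda_i)$, which
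are exponential functions of $s$.
\end{proof}

\begin{lem}\label{lem. ramified}
Let $p\in R$, and suppose that $\pi_p^{H_p}\neq0$. Then $J_p(s,f)$ has
a simple pole at $s=0$ for some $f$.
\end{lem}

\begin{proof}
Choose $\phi_1,\phi_2\in\pi_p^{H_p}$ with
$\fb(\phi_1\otimes\phi_2)\neq0$. Let $\D_p^+$ and $\D_p^-$ consist of
the elements that commute and anticommute with $x_p$. Near $x_p$ we
have coordinates $y=(1+u)^{-1}(x_p+z)(1+u)$, with $z\in\D_p^+$ and
$u\in\D_p^-$. Let $f_0(\xi(y))$ be $\phi_1\otimes\phi_2$ when $z$ and
$u$ lie in small lattices, and let $f_0$ vanish elsewhere. The element
$y^2-d_p$ is conjugate by $1+u$ to $z(2x_p+z)$, which lies in $H_p$
for $z\neq0$. By (\ref{equ. coordinates}), $J_p(s,f)$ is a nonzero
exponential function times $\int|\nu(z)|^{s-n}\mathrm{d}z$. Since
$|\nu(z)|^{-n}\mathrm{d}z$ is a Haar measure on $H_p$, this integral
has a simple pole at $s=0$.
\end{proof}

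\section{Intertwining operators}\label{sec. intertwining}

Let $M_v(s)$ be the local intertwining operator attached to $\xi(0)$,
composed with the flip of $\pi_v\otimes\pi_v$. At every place put
$$\rho_v(s)=\frac{L(2s,\Pi_v\times\Pi_v)}
{L(1+2s,\Pi_v\times\Pi_v)\,\varepsilon(2s,\Pi_v\times\Pi_v)},\qquad
\CN_v(s)=\rho_v(s)^{-1}M_v(s).$$
Then $M(s)=\rho(s)\bigotimes_{v\in S}\CN_v(s)$ with
$\rho=\prod_v\rho_v$. The functional equation of
$\Lambda(s,\sigma\times\sigma)$ gives
\begin{equation}\label{equ. rho}
\rho(s)=e^{cs}\prod_{i=1}^k
\frac{\Lambda(i-2s,\sigma\times\sigma)}
{\Lambda(i+2s,\sigma\times\sigma)},
\end{equation}
where $c$ is bounded in terms of the conductor. In particular
$\rho(0)=-1$.

For $v\notin R$, the operator $\CN_v(s)$ is rational in $s$ or
$p^{-s}$ on each $K'_v$-type. It is unitary on $\re s=0$ and satisfies
$\CN_v(-s)\CN_v(s)=1$ \cite[Theorem 2.1]{ar2}. It is holomorphic in a
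strip $|\re s|<\delta_1$, where $\delta_1>0$ depends only on $N$
\cite[\S4]{ms}.

\begin{lem}\label{lem. sign}
We have $M(0)=-1$.
\end{lem}

\begin{proof}
Since $M(0)^2=1$, it is enough to show that
$\bigotimes_{v\in S}\CN_v(0)$ is a positive scalar.

For $v\notin R$ we have $\CN_v(0)=1$. We recall the standard argument.
With the Tits representatives of the Weyl group, the normalized
operators are multiplicative \cite[\S2.3]{ar3}. Moreover the operator
on $\varrho\times\varrho$ is the identity when $\varrho$ is
essentially square-integrable \cite[Proposition 6.3]{ks}. The relevant
Tits representative differs from $\xi(0)$ by a central element of the
Levi subgroup, which acts trivially. Let $\pi_v$ be the Langlands
quotient of $X=\varrho_1\times\cdots\times\varrho_j$. The normalized
operator from the standard module
$\varrho_1\times\varrho_1\times\cdots\times\varrho_j\times\varrho_j$
to $X\times X$ is holomorphic and nonzero. It stays nonzero after
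projection to $\pi_v\times\pi_v$, because the latter is irreducible,
is the Langlands quotient of that standard module, and occurs in it
once. By multiplicativity, $\CN_v(0)$ is the identity on the image.

Now let $p\in R$. For large $y\in\D_p$ we have
$$f_s(\xi(y))=|\nu(y)|^{-2s-N}(\pi_p(y^{-1})\otimes\pi_p(y))f(1).$$
By Schur orthogonality, the average of $\pi_p(y^{-1})\otimes\pi_p(y)$
over the compact group $\FG(\BQ_p)$ is a positive multiple of the
flip. So $M_p(s)$ has a simple pole at $0$, and its residue is a
positive scalar. On the other hand
$\varepsilon(\frac12,\Pi_p\times\Pi_p)=1$, since $\Pi_p$ has trivial
central character \cite{buh}. If $k=1$, it follows that $\rho_p$ has a
simple pole at $0$ with positive residue. If $\sigma_p$ is
supercuspidal, then for some $j\geq1$ the ratio of L-factors in
$\rho_p$ is
$$\prod_{i=1}^k\frac{1-p^{-j(2s+i)}}{1-p^{-j(2s+1-i)}}.$$
In both cases $\CN_p$ is holomorphic at $0$, and $\CN_p(0)$ is a
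nonzero real scalar of sign $(-1)^{k-1}$. As $|R|$ is even, the lemma
follows.
\end{proof}

Put $q(s)=sL(1+2s,\sigma\times\sigma)$. It is entire. By convexity and
by \cite{br},
\begin{equation}\label{equ. q}
q(s)\ll(2+\|\lambda_\pi\|)^A\quad(|s|\leq1),\qquad
|q(0)|\gg(2+\|\lambda_\pi\|)^{-A}.
\end{equation}

\begin{lem}\label{lem. bound for M}
There exists $0<\delta_0<1$, independent of $\pi$, such that
$q(s)M(s)$ is holomorphic for $|s|\leq\delta_0$. In this disc
$\|q(s)M(s)f\|\ll C^A\|f\|$ for all $f$ of size $C$.
\end{lem}

\begin{proof}
The exponents of all the $\sigma_v$ are at most
$\frac12-\frac1{r^2+1}$ in absolute value \cite[\S3]{ms}. Hence, in a
small disc, the gamma quotients in (\ref{equ. rho}) are holomorphic
and $O(C^A)$, and the Euler products with $i\geq2$ are bounded above
and below. The finite part of the factor $i=1$ is $-q(-s)/q(s)$. So
$q\rho$ is holomorphic and $O(C^A)$.

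It remains to bound $\CN_v$. For $v\in R$ there are finitely many
possible pairs $(\pi_v,\Pi_v)$, and each $\CN_v$ is holomorphic at
$0$.

Let $v=\infty$. Embed $\pi_\infty$ in a principal series with
exponents $\lambda_i$. Then $M_\infty(s)$ is the restriction of a
product of $N^2$ operators of rank one, with parameters
$z=2s+\lambda_i-\lambda_j$. On the weight $w$ of $\SO(2)$, such an
operator is a constant times
$$2^{-z}\,\Gamma(z)\,\Gamma(\tfrac{z+1+w}2)^{-1}
\Gamma(\tfrac{z+1-w}2)^{-1},$$
and only weights $w=O(C)$ occur. The zeros of $\rho_\infty$ also lie
where one of the $z$ is an integer. So the poles $s_0$ of $\CN_\infty$
on the given type have bounded multiplicities, and they lie in at most
$N^2$ cosets of $\frac12\BZ$. When $\re s$ is a large multiple of $C$,
the operator is holomorphic and invertible. Since
$\CN_\infty(-s)=\CN_\infty(s)^{-1}$, we get
$\delta_1\leq|\re s_0|\ll C$. Now multiply $\CN_\infty$ by the
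Blaschke product of its poles in one half-plane, and apply the maximum
principle. For $|\re s|\leq\delta_1/2$ this gives
$$\|\CN_\infty(s)\|\leq\prod_{s_0}
\Bigl(1+\frac{2\delta_1}{|\re s_0|}\Bigr)\ll C^A.$$

Finally let $p\in S\setminus R$. The supercuspidal support of $\pi_p$
lies in finitely many inertial classes. On each class, the
intertwining operator on vectors of our fixed level is a rational
function of the unramified twist, whose denominator is a product of
rank one factors. So $\CN_p$ has bounded degree in $p^{-s}$. The
maximum principle in this variable shows that $\CN_p$ is bounded for
$|\re s|\leq\delta_1/2$.
\end{proof}

\section{Periods as residues}\label{sec. residue}

\subsection{The residue formula}
For $\re s>n$ and $K'$-finite $f$, put
$$j_E(s,f)=J_S(s,f)\prod_{p\notin S}Z_p(s).$$
The field $E$ enters only through the factor $L_E(s)$. So for any two
admissible fields $E$ and $E_0$,
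\begin{equation}\label{equ. comparison}
j_E(s,f)=j_{E_0}(s,f)\,L_E(s)/L_{E_0}(s).
\end{equation}
Let $\Lambda^T$ be Arthur's truncation operator. The next lemma is the
Maass-Selberg relation used in \cite{jlr} and \cite{moy}. We give the
proof because we need to know how its terms depend on $E$.

\begin{lem}\label{lem. unfolding}
There are positive numbers $a_E,b_E,c_E$, independent of $\pi$ and
$f$, such that for $T$ large in terms of $E$,
\begin{multline*}
\int_{[\FH']}\Lambda^T\CE(s,f)(h\gamma)\dd h\\
=a_E\,b_E^s\,j_E(s,f)
+\frac{c_E}{s}\bigl(e^{sT}I_E(f)-e^{-sT}I_E(M(s)f)\bigr).
\end{multline*}
In particular $j_E(s,f)$ is meromorphic on $\BC$.
\end{lem}

\begin{proof}
For $\re s>n$, the function $\Lambda^T\CE(s,f)$ is the sum over
$\FP(\BQ)\backslash\FG'(\BQ)$ of
$$f_s\mathbf{1}_{\Ht\leq T}-(M(s)f)_{-s}\mathbf{1}_{\Ht>T}.$$
We unfold along the two orbits of \S\ref{subsec. orbits}. Since $\Ht$
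is bounded above on $\FH'(\BA)\gamma$, the open orbit contributes
$\int_{\FG(\BA)\backslash\FH'(\BA)}\fb(f_s(h\gamma))\dd h$. The matrix
$\gamma$ is upper triangular with central entries, so left translation
by $\gamma$ multiplies $f_s$ by
$\prod_{v\in S}|c_v|^{N(s+n)}$. Now (\ref{equ. gamma}) and Proposition
\ref{prop. unramified} give the first term.

On the closed orbit, integrate first over
$\FP_x(\BQ)\backslash\FP_x(\BA)$. The modulus character cancels the
shift by $n$ in $f_s$. So the first summand gives a positive constant
times
$$\frac{e^{sT}}s\int_{\FP_x(\BA)\backslash\FH'(\BA)}
\int_{[\FH]^2}f_0(\xi(x)h\gamma)(h_1,h_2)\dd h_1\dd h_2\dd h.$$
Substitute $gh$ for $h$, and use $\xi(x)g=g\,\xi(g^{-1}xg)$. The inner
integral becomes $\mu_E\otimes\mu_E$. For $p\notin S$, the group
$\FH'(\BZ_p)$ is transitive on the closed orbit and
$\xi(g_p^{-1}xg_p)\in K'_p$, so these places contribute a constant. By
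(\ref{equ. gamma}), what is left is a positive multiple of $I_E(f)$.
The second summand is treated in the same way.
\end{proof}

Let $\ell_E$ be the leading Taylor coefficient at $s=0$ of
$\prod_{j=1-n}^{n}L^S(s+j,\eta_E)$. By the functional equation, the
order of vanishing of this product does not depend on the admissible
field $E$. Since $\sum_{j=1}^n(j-\frac12)=n^2/2$, we also get
\begin{equation}\label{equ. ell}
|\ell_E|\asymp\Delta_E^{n^2/2}L(1,\eta_E)^2.
\end{equation}

\begin{prop}\label{prop. residue}
The function $j_E(s,f)$ has at most a simple pole at $0$. There is a
constant $c_0\neq0$, independent of $\pi$, $f$ and $E$, such that
$$I_E(f)=\frac{c_0}{\ell_E}\Res_{s=0}j_E(s,f).$$
\end{prop}

\begin{proof}
The left side in Lemma \ref{lem. unfolding} is holomorphic at $0$.
This gives the first assertion. By Lemma \ref{lem. sign} it also gives
$$I_E(f)=-\frac{a_E}{2c_E}\Res_{s=0}j_E(s,f).$$
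To find the constant, let $\pi$ be trivial. Then $I_E$ is a nonzero
linear form which does not depend on $E$, and
$L_E(s)=\prod_{j=1-n}^nL^S(s+j,\eta_E)$. So (\ref{equ. comparison})
shows that $\ell_Ea_E/c_E$ is independent of $E$.
\end{proof}

\begin{cor}\label{cor. ratio}
Suppose that $\mu_{E_0}$ is nonzero on $\pi^K$. Then for every
admissible $E$ and every smooth $\phi\in\pi^K$,
$$\mu_E(\phi)^2=\mu_{E_0}(\phi)^2\,\frac{\ell_{E_0}}{\ell_E}\,
\lim_{s\to0}\frac{L_E(s)}{L_{E_0}(s)}.$$
\end{cor}

\begin{proof}
By Lemma \ref{lem. test section} and continuity, $I_{E_0}(f)\neq0$ for
some $K'$-finite $f$. Then $j_{E_0}(s,f)$ has a simple pole at $0$, so
$L_E/L_{E_0}$ is holomorphic there by (\ref{equ. comparison}).
Proposition \ref{prop. residue} now shows that $I_E$ is the stated
multiple of $I_{E_0}$. Evaluate at $f^\phi$.
\end{proof}

\subsection{Bounding the periods}
Fix one admissible field $E_0$, and let $0<\delta\leq\delta_0$.

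\begin{lem}\label{lem. a priori}
If $f$ has size $C$, then on the circle $|s|=\delta$ we have
$$q(s)\,j_{E_0}(s,f)\ll C^A\,\|f\|\,|\re s\cdot\im s|^{-1}.$$
\end{lem}

\begin{proof}
Write $\mathcal{B}$ for the right side. The inner product formula for
truncated Eisenstein series \cite[IV.2.3]{mw2} gives, for all large
$T$,
$$\|\Lambda^T\CE(s,f)\|^2\ll e^{2T}\,(\|f\|+\|M(s)f\|)^2
\bigl(|\re s|^{-1}+|\im s|^{-1}\bigr).$$
A fixed derivative of $\CE(s,f)$ is a sum of boundedly many Eisenstein
series, whose sections have size $O(C)$ and norm $O(C^A\|f\|)$. For
$y$ in a Siegel set, take $T=\Ht(y)+O(1)$ and apply Sobolev's
inequality on a ball of fixed radius around $y$. By Lemma
\ref{lem. bound for M}, each derivative of $q(s)\CE(s,f)$ at $y$ is
$O(\mathcal{B}e^{A'\Ht(y)})$, where $A'$ does not depend on the
derivative. Truncation maps functions of uniform moderate growth
continuously to bounded functions \cite[Lemma 1.4]{ar1}. Hence
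$q(s)\Lambda^T\CE(s,f)=O(\mathcal{B})$ everywhere, for fixed $T$. The
terms $q(s)I_{E_0}(f)$ and $q(s)I_{E_0}(M(s)f)$ are $O(C^A\|f\|)$, by
Sobolev's inequality on $[\FG]$. Since $[\FH']$ has finite volume,
Lemma \ref{lem. unfolding} completes the proof.
\end{proof}

Fix an orthonormal basis of $L^2([\FG]/K)$ made of eigenfunctions of
the Laplacian, each lying in an irreducible subrepresentation. For a
member $\phi$ of this basis, let $C_\phi$ be two plus its eigenvalue.
Then $\CS_l(\phi)\ll C_\phi^l$ and $\|\lambda_\pi\|\ll C_\phi^A$.

\begin{prop}\label{prop. period bound}
Let $\phi\in\pi$ be a member of the basis, and suppose that $r\geq2$.
For all admissible $E$,
$$|\mu_E(\phi)|^2\ll
C_\phi^A\,\frac{\langle|L_E|\rangle_\delta}
{\Delta_E^{n^2/2}L(1,\eta_E)^2}.$$
\end{prop}

\begin{proof}
Let $f$ have size $C$ and norm one. By Lemmas \ref{lem. bound for M}
and \ref{lem. unfolding}, $F_E(s)=s\,q(s)j_E(s,f)$ is holomorphic for
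$|s|\leq\delta$. Jensen's inequality and (\ref{equ. comparison}) give
$$\log|F_E(0)|\leq\langle\log|F_{E_0}|\rangle_\delta
-\langle\log|L_{E_0}|\rangle_\delta+\langle\log|L_E|\rangle_\delta.$$
The first term is at most $A\log C$ by Lemma \ref{lem. a priori},
since $\log|\re s\cdot\im s|$ is integrable on the circle.

Consider the second term. As $r\geq2$, the function $L_{E_0}$ is
entire. It is at most $C^A$ on the disc $|s|\leq4n$, and
$|L_{E_0}(2n)|\gg1$ by the Euler product. By the Poisson-Jensen
formula, the nonnegative function $A\log C-\log|L_{E_0}|$ is a
positive combination of Green functions and Poisson kernels of this
disc. The mean of each of these over $|s|=\delta$ is at most a
constant, depending on $\delta$, times its value at $2n$. So the
second term is $O(\log C)$.

The third term is at most $\log\langle|L_E|\rangle_\delta$. Since
$F_E(0)=q(0)\Res_{s=0}j_E(s,f)$, Proposition \ref{prop. residue} and
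(\ref{equ. q}) give
$$|I_E(f)|\ll C^A\,|\ell_E|^{-1}\langle|L_E|\rangle_\delta.$$
Apply this to the $K'_\infty$-isotypic components of $f^\phi$ and sum.
The proposition follows from Lemma \ref{lem. test section} and
(\ref{equ. ell}).
\end{proof}

\section{Proof of the main theorems}\label{sec. proof}

\subsection{Proof of Theorem \ref{thm. main}}
By Weyl's law, it suffices to prove the bounds for the nonconstant
members $\phi\in\pi$ of the basis, with $C_\phi^A$ in place of
$\CS_l(\phi)$.

Suppose first that $\pi=\chi\circ\nu$ with $\chi\neq1$. The reduced
norms from the centralizer of $E$ are the norms from $\BA_E^\times$.
So $\mu_E(\phi)=0$ unless $\chi=\eta_E$. In that case $E$ is
unramified outside $S$, and $\Delta_E$ is bounded.

Now let $r\geq2$. By Lemma \ref{lem. odd} we may assume that $\pi$ is
self-dual and that $k$ is odd. Then $k\mid m$, and
$$L_E(s)=\prod_{|j|\leq(k-1)/2}L^S(\tfrac12+j+s,\sigma\otimes\eta_E).$$
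The conductor of $\sigma\otimes\eta_E$ is $\asymp\Delta_E^r$. Let
$|s|=\delta$. The factors with $j>0$ are $O(C_\phi^A)$. By the
functional equation, those with $j<0$ are
$O(C_\phi^A\Delta_E^{r|j|+O(\delta)})$. Their exponents add up to
$r(k^2-1)/8=\frac n4(k-\frac1k)$. Proposition
\ref{prop. period bound} and Siegel's theorem therefore give
\begin{equation}\label{equ. final}
|\mu_E(\phi)|^2\ll C_\phi^A\,
\Delta_E^{-\frac{n^2}2+\frac n4(k-\frac1k)+O(\delta)}\,
\bigl\langle|L^S(\tfrac12+s,\sigma\otimes\eta_E)|\bigr\rangle_\delta.
\end{equation}
The constant in $O(\delta)$ depends only on $n$. By convexity the last
factor is $O(C_\phi^A\Delta_E^{r/4+O(\delta)})$, so that
\begin{equation}\label{equ. convex}
|\mu_E(\phi)|^2\ll C_\phi^A\,
\Delta_E^{-\frac{n^2}2+\frac n4(k+\frac1k)+O(\delta)}.
\end{equation}
If $n$ is even, the exponent is largest at $k=m$, where it equals
$-2\kappa+2\vartheta+O(\delta)$.

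Let $n$ be odd. If $k<n$, then $k+1/k\leq n/3+1\leq n-1/n$, and the
exponent in (\ref{equ. convex}) is at most $-2\kappa+O(\delta)$. If
$k=n$, then $r=2$. The central character of $\sigma$ has order
dividing both $2$ and $n$, so it is trivial. V. Blomer and G. Harcos
\cite[Theorem 2]{bh} proved that
$L(\frac12+it,\sigma\otimes\eta_E)\ll\Delta_E^{3/8+\epsilon}$, with
polynomial dependence on $t$ and on the parameters of $\sigma$. By the
Phragm\'en-Lindel\"of principle, the exponent in (\ref{equ. final})
becomes $-2\kappa+\frac38+O(\delta)$. Taking $\delta$ small in terms
of $\epsilon$ proves the first assertion.

If $K_p$ contains the image of $\CO_p^\times$ for some $p\in R$, then
$\pi_p$ is a character. Its parameter is a twist of $[N]$, so
$r\geq2$ forces $k=1$. Now (\ref{equ. convex}) gives the second
assertion.\qed

\subsection{Proof of Theorem \ref{thm. sharp}}
(1) By Minkowski's inequality it is again enough to treat one basis
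vector, and only the case $k=n$ remains. Here the approximate
functional equation has length $O(C_\phi^AX^{1+\delta})$. The
quadratic large sieve \cite{hb} gives in the usual way
$$\sum_{\Delta_E\leq2X}|L^S(\tfrac12+s,\sigma\otimes\eta_E)|^2
\ll C_\phi^AX^{1+O(\delta)},\qquad|s|=\delta.$$
The assertion follows from (\ref{equ. final}) and the Cauchy-Schwarz
inequality.

\medskip\noindent
(2) After scaling $x_\infty$ we may assume that $d_\infty=-1$. We
construct $\sigma$, and then show that the corresponding $\pi$ has a
nonzero period.

\paragraph{The representation $\sigma$}
Let $\FG_1$ be the projective unit group of the quaternion algebra
ramified exactly at $R$. It contains the torus
$\FT=E_0^\times/\BQ^\times$. For $p\in R$, the space
$\FT(\BQ_p)\backslash\FG_1(\BQ_p)$ is infinite. So $\FG_1(\BQ_p)$ has
an irreducible representation of dimension greater than one with a
$\FT(\BQ_p)$-fixed unit vector. Let $\Psi_p$ be the matrix coefficient
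of this vector. At the other primes let $\Psi_p$ be the characteristic
function of a hyperspecial subgroup. Let $\Psi_\infty\geq0$ be
bi-invariant under the compact group $\FT(\BR)$, positive on it, and
supported close to it.

If this support is small enough, only $\FT(\BQ)$ contributes to the
automorphic kernel of $\Psi$ on $[\FT]\times[\FT]$. Its integral is
then positive. Hence some automorphic representation on which $\Psi$
acts nontrivially has a nonzero $\FT$-period. Its transfer $\sigma$ to
$\PGL_2$ is cuspidal. It is supercuspidal at $R$ and unramified at the
other primes, and $\sigma_\infty$ has an $\SO(2)$-fixed vector. By
\cite{wa} and \cite{tu},
$$L(\tfrac12,\sigma)L(\tfrac12,\sigma\otimes\eta_{E_0})\neq0,\qquad
\varepsilon(\tfrac12,\sigma_p)
\varepsilon(\tfrac12,\sigma_p\otimes\eta_p)\eta_p(-1)=-1\quad(p\in R).$$
Let $\pi$ be the representation with transfer $\Pi=\Speh(\sigma,n)$.
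Since $n$ is odd, the parameter $\sigma_p\otimes[n]$ is symplectic and
satisfies (\ref{equ. dichotomy}). So $\pi_p^{H_p}\neq0$ for $p\in R$.

\paragraph{The pole}
Take $E=E_0$ and let $Z(s)=\prod_vZ_v(s)$. We have
\begin{align*}
\wedge^2(\sigma\otimes[n])&=\Sym^2[n]\oplus(\Ad\,\sigma\otimes\wedge^2[n]),\\
\Sym^2(\sigma\otimes[n])&=\wedge^2[n]\oplus(\Ad\,\sigma\otimes\Sym^2[n]).
\end{align*}
Here $\Sym^2[n]$ (resp. $\wedge^2[n]$) is the sum of the $[2a+1]$ with
$0\leq a<n$ and $a$ even (resp. odd). In $Z_v(s)$, a factor $[2a+1]$
stands for the product of the shifts by $-a,\dots,a$.

The function $\Lambda(s,\Ad\,\sigma)$ is finite and nonzero at the
integers, and
$\Lambda(s,\sigma)\Lambda(s,\sigma\otimes\eta_{E_0})$ is finite and
nonzero on $\frac12+\BZ$. The complete zeta function has simple poles
at $0$ and $1$. So at $s=0$ the numerator of $Z(s)$ has a pole of
order $n$, and the denominator has one of order $n-1$. For $p\in R$
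the corresponding orders for $Z_p(s)$ are $(n+1)/2$ and $(n-1)/2$.
Thus $Z$ and each $Z_p$ with $p\in R$ have a simple pole at $0$.

With the local sections of Lemmas \ref{lem. real} and
\ref{lem. ramified}, the function
$$j_{E_0}(s,f)=Z(s)\prod_{v\in S}J_v(s,f_v)/Z_v(s)$$
has a simple pole at $0$. By Proposition \ref{prop. residue},
$I_{E_0}(f)\neq0$. Hence $\mu_{E_0}(\phi)\neq0$ for some smooth
$\phi\in\pi^K$, if $K$ is small enough.

\paragraph{Final proof}
Apply Corollary \ref{cor. ratio} to this $\phi$. By the functional
equation, the product of the noncentral factors of $L_E(s)$ vanishes
at $0$ to an order independent of $E$. Its leading coefficient has
absolute value $\asymp\Delta_E^{(n^2-1)/4}$. Together with
(\ref{equ. ell}), this gives the asserted size of $|\mu_E(\phi)|^2$.

All the admissible twists $\sigma\otimes\eta_E$ have root number $1$.
For such a family, the series
$\sum_E|L(\frac12,\sigma\otimes\eta_E)|\Delta_E^{-w}$ diverges for
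every $w<1$. This follows from the pole at $w=1$ of the Dirichlet
series by which S. Friedberg and J. Hoffstein prove
\cite[Theorem B]{fh}. Since $L(1,\eta_E)\ll\log\Delta_E$, the last
assertion of the theorem follows.\qed

\subsection{Proof of Corollary \ref{cor. counting}}
Take $S=R\cup\{\infty\}$, $K_p=\FG(\BQ_p)$ for $p\in R$, and
$x_\infty\in\mathcal{X}_\pm$. Finitely many choices of $(x_v)$ cover
all $d$. For $E=\BQ(\sqrt d)$, choose $g$ so that
$g_\infty^{-1}\sqrt d\,g_\infty=\sqrt{|d|}\,x_\infty$. Let $H_\infty$
be the stabilizer of $x_\infty$ in $\FG(\BR)$, and choose
$\beta\in C_c^\infty(\FG(\BR))$ with
$\int_{H_\infty}\beta(uh)\dd h=w(ux_\infty u^{-1})$. Put
$\Phi=\beta\otimes\mathbf{1}_K$ and
$\phi(y)=\sum_{a\in\FG(\BQ)}\Phi(ay)$. Then $\mu(\phi)$ is a fixed
positive multiple of $\int w$, and
$$\mu_E(\phi)=\sum_{a\in\FG(\BQ)/\FH(\BQ)}
\int_{\FH(\BA)}\Phi(ahg)\dd h.$$
The cosets correspond to the square roots $a\sqrt d\,a^{-1}$ of $d$ in
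$\D$. Two embeddings of $\CO_E$ in $\CO_p$ that are conjugate under
$\FG(\BQ_p)$ are conjugate under $K_p$. So the finite part of the
integral vanishes unless $a\CO_Ea^{-1}\subset\CO$, and in that case it
is a positive number independent of $a$. The real part is a multiple
of $w(a\sqrt d\,a^{-1}/\sqrt{|d|})$ by a positive number independent
of $a$ and $w$. The second assertion of Theorem \ref{thm. main} now
gives the corollary.\qed

\end{document}
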